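\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Nn}{\mathsf N}
\newcommand{\Fn}{\mathsf F}
\newcommand{\mass}{\mathbf m}
\newcommand{\id}{\mathrm{id}}
\newcommand{\DSH}{\mathrm{DSH}}
\DeclareMathOperator{\Op}{Op}

\title[Sharp mixing and spectral gap for K\"ahler automorphisms]{Sharp mixing of all orders and spectral gap for automorphisms of compact K\"ahler manifolds}
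\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler manifold with simple action on cohomology, main dynamical degree $d_p$ and auxiliary degree $\delta$. We prove that, for $\Cc^\gamma$ observables with $0<\gamma\le2$, its measure of maximal entropy is mixing of all orders at every rate larger than $(\delta/d_p)^{\gamma/2}$. This threshold does not depend on the order and cannot be lowered in general. We also obtain a spectral gap for the action of $f$ on H\"older observables. The Berry--Esseen theorem, a local large deviation principle and the almost sure invariance principle follow.
\end{abstract}

\maketitle

\noindent{\bf Notation.}
We write $\langle S,\Phi\rangle$ for a current or a measure $S$ evaluated on $\Phi$, and $x\lesssim y$ when $x\le Cy$ for a constant $C$. Unless otherwise stated, forms are smooth, complex-valued and of pure bi-degree. On a compact K\"ahler manifold $(X,\omega)$ of dimension $k$, the class of a closed current $T$ is $\{T\}$, and the mass of a positive $(q,q)$-form $T$ is $\mass(T):=\int T\wedge\omega^{k-q}$. An operator on forms is \emph{smoothing} if its kernel is a smooth form on $X\times X$. A function $g$ is \emph{d.s.h.} if it is a difference of two quasi-plurisubharmonic functions. Its norm $\|g\|_{\DSH}$ is $\|g\|_{L^1}$ plus the least mass of positive closed currents $R^\pm$ with $i\de\db g=R^+-R^-$.

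\section{Introduction}

Let $f$ be a holomorphic automorphism of a connected compact K\"ahler manifold $(X,\omega)$ of dimension $k\geq 1$. Its dynamical degrees $d_0,\dots,d_k$ are the spectral radii of $f^*$ on the groups $H^{q,q}(X,\C)$. Throughout the paper, $f$ has \emph{simple action on cohomology}. This means that one degree $d_p$ exceeds all the others, that $d_p$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}(X,\C)$, and that the remaining eigenvalues on this group have smaller modulus. The \emph{auxiliary degree} $\delta<d_p$ is the largest of these moduli and of the $d_q$ with $q\ne p$. Since $d_0=d_k=1$, we have $1\le p\le k-1$.

By the work of Cantat, Dinh--Sibony and De Th\'elin--Dinh \cite{Cantat,DTD,DS05,DS10JAG}, $f$ has exactly one invariant probability measure $\mu$ of maximal entropy. It is the product $T_+\wedge T_-$ of the Green currents of $f$ and $f^{-1}$. We are interested in the speed at which $\mu$ mixes.

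\begin{definition}\label{d:mixing}
Let $E$ be a normed space of functions that maps continuously to $L^r(\mu)$ for all $1\le r<\infty$. The measure $\mu$ is \emph{mixing of order $\kappa\geq 1$ on $E$ with rate $\theta_\kappa<1$ and constant $C_\kappa$} if
\[
\Big|\Big\langle\mu,\prod_{j=0}^\kappa g_j\circ f^{n_j}\Big\rangle-\prod_{j=0}^\kappa\langle\mu,g_j\rangle\Big|
\le C_\kappa\,\theta_\kappa^{\min_j(n_j-n_{j-1})}\prod_{j=0}^\kappa\|g_j\|_E
\]
for all $g_0,\dots,g_\kappa\in E$ and all integers $0=n_0\le\dots\le n_\kappa$.
\end{definition}

Dinh and Sibony \cite{DS10} proved this property for $\kappa=1$ and H\"older observables. Bianchi and Dinh \cite[Theorem 1.2]{BD} proved it for every $\kappa$ on $E=\Cc^\gamma$, $0<\gamma\le2$, with
\[
\theta_\kappa=(\delta'/d_p)^{(\gamma/2)^{\kappa+1}/2}\qquad\text{for any }\delta<\delta'<d_p.
\]
Vergamini and Wu \cite{VW}, following \cite{Wu}, treated d.s.h.\ observables with $\theta_\kappa=(\delta'/d_p)^{1/2}$, for $\delta'$ close enough to $d_p$. Our first theorem replaces these two exponents by $\gamma/2$ and $1$. It also requires only one of the gaps $n_j-n_{j-1}$ to be large.

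\begin{theorem}\label{t:mixing}
Let $f$ be a holomorphic automorphism of a compact K\"ahler manifold with simple action on cohomology, and let $\mu,d_p,\delta$ be as above. Take $\delta<\delta'<d_p$ and $0<\gamma\le2$. There is a constant $C$ such that, for all $1\le l\le\kappa$, all $g_0,\dots,g_\kappa\in\Cc^\gamma(X)$ and all $0=n_0\le\dots\le n_\kappa$,
\begin{multline}\label{e:main}
\Big|\Big\langle\mu,\prod_{j=0}^\kappa g_j\circ f^{n_j}\Big\rangle
-\Big\langle\mu,\prod_{j<l} g_j\circ f^{n_j}\Big\rangle\Big\langle\mu,\prod_{j\ge l} g_j\circ f^{n_j}\Big\rangle\Big|\\
\le C^\kappa\Big(\frac{\delta'}{d_p}\Big)^{\frac\gamma2(n_l-n_{l-1})}\prod_{j=0}^\kappa\|g_j\|_{\Cc^\gamma}.
\end{multline}
In particular, $\mu$ is mixing of every order $\kappa$ on $\Cc^\gamma$, with
\[
\theta_\kappa=(\delta'/d_p)^{\gamma/2}\qquad\text{and}\qquad C_\kappa=\kappa C^\kappa.
\]
The statements for $\gamma=2$ also hold for d.s.h.\ observables and the norm $\|\cdot\|_{\DSH}$, if $C$ is allowed to depend on $\kappa$.
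\end{theorem}

The rate is optimal: on a suitable complex torus, for every $\gamma$ and $\kappa$, no rate smaller than $(\delta/d_p)^{\gamma/2}$ is possible, see Remark \ref{r:sharp}. Multilinear interpolation, applied to the case $\gamma=2$ of \cite{BD}, would remove the dependence of the rate on $\kappa$, but would only give the exponent $\gamma/4$.

Our second theorem is a spectral gap. It corresponds to an estimate in which all the gaps contribute at once, see \eqref{e:multigap}.

\begin{theorem}\label{t:gap}
Let $f,\mu,d_p,\delta',\gamma$ be as in Theorem \ref{t:mixing}. There are a seminorm $\|\cdot\|_\diamond$ on $\Cc^\gamma(X)$ and a constant $C$ such that, for all $g,\varphi\in\Cc^\gamma(X)$,
\begin{enumerate}
\item[(i)] $|\langle\mu,\varphi\rangle|\le\|\varphi\|_\diamond\le C\|\varphi\|_{\Cc^\gamma}$;
\item[(ii)] $\|g\varphi\|_\diamond\le C\|g\|_{\Cc^\gamma}\|\varphi\|_\diamond$;
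\item[(iii)] $\|\varphi\circ f-\langle\mu,\varphi\rangle\|_\diamond\le(\delta'/d_p)^{\gamma/4}\|\varphi\|_\diamond$.
\end{enumerate}
\end{theorem}

Property (ii) allows us to perturb the composition operator by H\"older weights. This gives the following refinements of the Central Limit Theorem of \cite{BD}.

\begin{corollary}\label{c:limit}
Let $f$ and $\mu$ be as above and let $g\colon X\to\R$ be H\"older continuous with $\langle\mu,g\rangle=0$. Set $S_n:=\sum_{j=0}^{n-1}g\circ f^j$ and $\sigma^2:=\sum_{n\in\Z}\langle\mu,g\,(g\circ f^n)\rangle$. The limit
\[
\mathcal P(t):=\lim_{n\to\infty}n^{-1}\log\langle\mu,e^{tS_n}\rangle
\]
exists and is analytic near $t=0$, with $\mathcal P'(0)=0$ and $\mathcal P''(0)=\sigma^2$. If $\sigma>0$, the following properties hold.
\begin{enumerate}
\item[(i)] {\rm(Berry--Esseen)} Uniformly in $x\in\R$,
\[
\mu\{S_n\le x\sigma\sqrt n\}=\frac1{\sqrt{2\pi}}\int_{-\infty}^xe^{-t^2/2}dt+O(n^{-1/2}).
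\]
\item[(ii)] {\rm(Large deviations)} For every small $\epsilon>0$, we have $n^{-1}\log\mu\{S_n>n\epsilon\}\to-I(\epsilon)$, where $I(\epsilon)=\epsilon^2/(2\sigma^2)+O(\epsilon^3)$ is the Legendre transform of $\mathcal P$.
\item[(iii)] {\rm(Almost sure invariance principle)} On some probability space there are a process $(S_n')$ with the same law as $(S_n)$ and a standard Brownian motion $B$ such that $S_n'=\sigma B(n)+o(n^\beta)$ almost surely. Here $\beta>1/4$ is any number fixed in advance.
\end{enumerate}
\end{corollary}

Large deviations and the invariance principle are posed as problems for H\'enon maps in \cite{List}, where automorphisms of K\"ahler manifolds are proposed as a parallel setting. To our knowledge, Theorem \ref{t:gap} and (i)--(iii) are new even for $k=2$. Results of this type were known for endomorphisms of $\mathbb P^k$ \cite{BDgap} and for smooth diffeomorphisms of real surfaces \cite{BCS}. We do not treat H\'enon maps or the local limit theorem here.

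An automorphism of positive entropy of a K\"ahler surface has simple action on cohomology, with $p=1$ and $\delta=1$ \cite{Cantat}. We thus have the following special case.

\begin{corollary}
Let $f$ be an automorphism of positive entropy of a compact K\"ahler surface. For $1<d'<d_1$ and $0<\gamma\le2$, its measure of maximal entropy is mixing of all orders, with rate $(d')^{-\gamma/2}$ on $\Cc^\gamma$ and rate $1/d'$ on d.s.h.\ functions. Theorem \ref{t:gap} and Corollary \ref{c:limit} apply to $f$.
\end{corollary}

\subsection*{Strategy of the proofs of Theorems \ref{t:mixing} and \ref{t:gap}}

The proofs in \cite{BD,DS10,VW} iterate $(f,f^{-1})$ on $X\times X$ for half of the available time, which costs a factor $1/2$ in the exponent. We work instead with $L:=d_p^{-1}f^*$ on smooth forms of all bi-degrees on $X$, closed or not. Set $\lambda:=(\delta/d_p)^{1/2}$.

We measure a form by the mass of the positive closed forms that dominate it, and interpolate slightly with the uniform norm. For the resulting norm, the growth of $L^n$ is almost that given by the dynamical degrees. In particular, $L^n$ has norm at most about $\lambda^{2n}$ in the four bi-degrees $(p\pm1,p\pm1)$. Moreover, suitable solution operators for $\de$, $\db$ and $\de\db$ are limits in norm of smoothing operators (Proposition \ref{p:green}).

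A homotopy identity, used once for $\db$ and once for $\de$, expresses $L^n$ in bi-degree $(p,p)$ through its action in these four bi-degrees and on cohomology. This gives a decay of about $\lambda^{2n}$ from a strong norm $\Nn$ to a weak norm $\Fn$ (Proposition \ref{p:decay}). We then show that $L$ has a spectral gap for the norms interpolating between $\Nn$ and $\Fn$. Multiplication by smooth functions is bounded for all these norms, and both theorems follow.

Several ingredients come from earlier work. The domination norm extends the norms of Dinh--Sibony for closed currents \cite{DS10JAG} and for gradients of functions \cite{DS06}. Our kernel is a Green form of Gillet--Soul\'e \cite{GS}, used in dynamics in \cite{DS05}, and bounding masses by cohomology on the blow-up of the diagonal goes back to \cite{DS04}. The norms $\Nn$ and $\Fn$ are $\de\db$-versions of the normal and flat norms \cite{Federer}. The idea of locating resonances by means of the exterior derivative and the action on cohomology appears for Anosov and linear pseudo-Anosov maps in \cite{BKL,FGL,Galli}. There it relies on uniform hyperbolicity, which is not available here.

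\section{Dominated forms and Green operators on compact K\"ahler manifolds}\label{s:forms}

The map $f$ plays no role in this section. We will use twice the following elementary form of the interpolation method of Lions--Peetre \cite{LP}. Given seminorms $\mathsf n_0,\mathsf n_1$ on a vector space and $0<t<1$, set
\[
[\mathsf n_0,\mathsf n_1]_t(v):=\inf\sum_j\mathsf n_0(v_j)^{1-t}\mathsf n_1(v_j)^t,
\]
the infimum being over the finite decompositions $v=\sum v_j$. This is the largest seminorm bounded by $\mathsf n_0^{1-t}\mathsf n_1^t$. A linear or bilinear map of norm $M_0$ for $\mathsf n_0$ and $M_1$ for $\mathsf n_1$ therefore has norm at most $M_0^{1-t}M_1^t$ for $[\mathsf n_0,\mathsf n_1]_t$.

For a $(q,0)$-covector $\xi$, set $\xi^\sharp:=i^{q^2}\xi\wedge\bar\xi$, so that $(\xi\wedge\zeta)^\sharp=\xi^\sharp\wedge\zeta^\sharp$. We call a $(q,q)$-form \emph{positive} if at each point it is a sum of such covectors $\xi^\sharp$. On a manifold of dimension $m$, this means that $T\wedge\phi^\sharp\ge0$ for all $(m-q,0)$-covectors $\phi$.

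\begin{definition}
Let $T,T'$ be positive forms of bi-degrees $(q,q)$ and $(r,r)$ on a complex manifold of dimension $m$. A $(q,r)$-form $v$ is \emph{dominated} by $(T,T')$, written $v\prec(T,T')$, if at each point we can write $v=\sum\xi_j\wedge\bar\zeta_j$ with $\sum\xi_j^\sharp\le T$ and $\sum\zeta_j^\sharp\le T'$.
\end{definition}

Identify forms of top degree with numbers by means of a volume form. Then $v\prec(T,T')$ if and only if
\begin{equation}\label{e:dom}
|v\wedge\phi\wedge\bar\psi|^2\le(T\wedge\phi^\sharp)(T'\wedge\psi^\sharp)
\end{equation}
for all covectors $\phi,\psi$ of bi-degrees $(m-q,0)$ and $(m-r,0)$. One implication is the Cauchy--Schwarz inequality. The other is the singular value decomposition of the sesquilinear form on the left with respect to the two Hermitian forms on the right, after dividing by their kernels.

\begin{lemma}\label{l:dom}
Assume that $v\prec(T,T')$ and $w\prec(R,R')$.
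\begin{enumerate}
\item[(i)] We have $v\wedge w\prec(T\wedge R,T'\wedge R')$. If the bi-degrees agree, then $v+w\prec(T+R,T'+R')$.
\item[(ii)] Domination is preserved by holomorphic pull-backs and by push-forwards under proper holomorphic submersions.
\item[(iii)] If $\Omega$ is a K\"ahler form, every $(q,r)$-form of pointwise $\Omega$-norm at most $1$ is dominated by $(c\,\Omega^q,c\,\Omega^r)$, where $c$ only depends on the dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) and the case of pull-backs follow from the definition. For a push-forward, apply \eqref{e:dom} to covectors pulled back from the base, take square roots, integrate along the fibre and use the Cauchy--Schwarz inequality. For (iii), expand the form in an $\Omega$-orthonormal coframe.
\end{proof}

\begin{definition}
For a form $v$ on $X$ and $0<\eta<1$, we set
\[
\|v\|_*:=\inf\sqrt{\mass(T)\mass(T')}\qquad\text{and}\qquad\|\cdot\|_\eta:=\big[\|\cdot\|_*,\|\cdot\|_\infty\big]_\eta,
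\]
where the infimum is over the smooth positive \emph{closed} forms $T,T'$ with $v\prec(T,T')$.
\end{definition}

Since $(T,T')$ can be replaced by $(cT,c^{-1}T')$, the number $\|v\|_*$ is also the infimum of $(\mass(T)+\mass(T'))/2$. Hence $\|\cdot\|_*$ satisfies the triangle inequality.

\begin{lemma}\label{l:norm}
We have $\|v\|_{L^1}\lesssim\|v\|_*\lesssim\|v\|_\eta\lesssim\|v\|_\infty$ and $\|v\wedge w\|_\eta\lesssim\|v\|_\eta\|w\|_\eta$.
\end{lemma}

\begin{proof}
If $v\prec(T,T')$, then $|v|\lesssim|T|^{1/2}|T'|^{1/2}$ pointwise, and $\|T\|_{L^1}\lesssim\mass(T)$ by positivity. This gives the first inequality. The next two follow from the bound $\|v\|_*\lesssim\|v\|_\infty$ given by Lemma \ref{l:dom}(iii). The class of a positive closed form $T$ has norm $\lesssim\mass(T)$, and the mass only depends on the class. So $\mass(T\wedge R)\lesssim\mass(T)\mass(R)$, and the wedge product is bounded for $\|\cdot\|_*$. We conclude by interpolation.
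\end{proof}

Let $H$ be the orthogonal projection onto harmonic forms and set $P:=\id-H$. The operator $H$ is smoothing, and its compositions with $\de$ and $\db$, on either side, vanish.

\begin{proposition}\label{p:green}
There is an operator $G$ of bi-degree $(-1,-1)$ on smooth forms, with $GH=HG=0$, such that
\begin{equation}\label{e:hodge}
P=\de\db G-\de G\db+\db G\de+G\de\db.
\end{equation}
Moreover, for all $0<\eta<1$ and $\tau>0$, each of the operators
\[
G,\qquad K:=G\de-\de G,\qquad K':=\db G-G\db
\]
is the sum of a smoothing operator and an operator of norm at most $\tau$ for $\|\cdot\|_\eta$. In particular, these three operators are bounded for $\|\cdot\|_\eta$.
\end{proposition}

The operators $K$ and $K'$ have bi-degrees $(0,-1)$ and $(-1,0)$. Their definitions and \eqref{e:hodge} give
\begin{equation}\label{e:homotopy}
\db K+K\db=P,\qquad\de K'+K'\de=P,\qquad\de K=-K\de,\qquad\db K'=-K'\db.
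\end{equation}

\begin{proof}
{\bf Construction of $G$.}
Let $\pi\colon Y\to X\times X$ be the blow-up of the diagonal $\Delta$, let $E$ be the exceptional divisor, and let $\widehat\omega$ be a K\"ahler form on $Y$. The two projections $\Pi_1,\Pi_2\colon Y\to X$ and their restrictions to $E$ are submersions. Indeed, near $E$, the coordinates $(x,y-x)$ identify $Y$ locally with the product of a chart of $X$ and the blow-up of a ball at its centre. We use the following fact, see \cite[\S1.3]{GS} and \cite[\S2]{DS05}: there is a smooth closed $(k-1,k-1)$-form $\Theta$ on $Y$ with
\[
\pi_*([E]\wedge\Theta)=[\Delta]\qquad\text{and}\qquad\{[E]\wedge\Theta\}=\pi^*\{[\Delta]\}.
\]

Let $u\le0$ be the logarithm of the squared norm of the canonical section of $\mathcal O(E)$ for a smooth metric. Then $\frac i{2\pi}\de\db u=[E]-\vartheta$ with $\vartheta$ smooth. Let $h$ be the harmonic form in the class of $[\Delta]$ for the product metric. The $\de\db$-lemma gives a smooth form $\Gamma_0$ with $\de\db\Gamma_0=\vartheta\wedge\Theta-\pi^*h$. Hence
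\[
\Gamma:=\tfrac i{2\pi}u\Theta+\Gamma_0\qquad\text{satisfies}\qquad\de\db\Gamma=[E]\wedge\Theta-\pi^*h.
\]

For a current $V$ on $Y$, set $\Op(V)v:=(\Pi_1)_*(V\wedge\Pi_2^*v)$. Then $\Op([E]\wedge\Theta)=\id$, and $\Op(\pi^*h)=H$ by the K\"unneth formula. In the above product charts, $u-\log|y-x|^2$ is smooth. Differentiating under the integral sign, we see that $G_0:=\Op(\Gamma)$ preserves smooth forms, and so does its transpose. The Leibniz rule gives
\[
\Op(\de\Gamma)=\de G_0-G_0\de,\qquad\Op(\db\Gamma)=\db G_0-G_0\db,
\]
and $\de\Op(\db\Gamma)+\Op(\db\Gamma)\de=\Op(\de\db\Gamma)=P$. So $G_0$ satisfies \eqref{e:hodge}. As $P$ commutes with $\de$ and $\db$, the same is true for $G:=PG_0P$. The difference $G-G_0$ is smoothing. It remains to prove the second assertion for $\Op(V)$, where $V$ is one of the integrable forms $\Gamma,\de\Gamma,\db\Gamma$.

\medskip\noindent{\bf Dyadic estimates.}
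Choose a smooth function $\chi\geq 0$ supported in $(-1,1)$ with $\sum_{j\in\Z}\chi(\cdot+j)=1$, and set $V_j:=\chi(u+j)V$ for $j\ge0$. Each $V_j$ is smooth and vanishes near $E$, so $\Op(V_j)$ is smoothing. We have $|V|_{\widehat\omega}\lesssim e^{-u/2}$, and the set $\{u\le1-j\}$ has volume $\lesssim e^{-j}$ in every fibre of $\Pi_1$. Therefore
\begin{equation}\label{e:dyadic1}
\|\Op(V_j)v\|_\infty\lesssim e^{-j/2}\|v\|_\infty,
\end{equation}
and $\sum_j\Op(V_j)v$ converges to $\Op(V)v$ uniformly, hence also for $\|\cdot\|_\eta$.

Consider the smooth closed forms $\Omega_j:=c\,\widehat\omega+i\de\db\log(e^u+e^{-j})$. Outside $E$, with $t_j:=e^u/(e^u+e^{-j})$, we have
\[
\Omega_j=c\,\widehat\omega-2\pi t_j\vartheta+t_j(1-t_j)\,i\de u\wedge\db u.
\]
Fix $c$ large, independently of $j$. Then $\Omega_j\ge\widehat\omega$ on $Y$, and $\Omega_j\ge\frac16\,i\de u\wedge\db u$ on the support of $V_j$. It follows that $|V_j|_{\Omega_j}\lesssim1+j$.

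Let $(q,r)$ be the bi-degree of $V$ and assume that $v\prec(T,T')$ with $T,T'$ closed. By Lemma \ref{l:dom}, $\Op(V_j)v$ is dominated by a constant times $(1+j)$ times the pair
\[
\big((\Pi_1)_*(\Omega_j^q\wedge\Pi_2^*T),\ (\Pi_1)_*(\Omega_j^r\wedge\Pi_2^*T')\big).
\]
These two forms are smooth, positive and closed. Since $\{\Omega_j\}$ does not depend on $j$, their masses are $\lesssim\mass(T)$ and $\lesssim\mass(T')$, uniformly in $j$. Thus
\begin{equation}\label{e:dyadic2}
\|\Op(V_j)v\|_*\lesssim(1+j)\|v\|_*.
\end{equation}
By \eqref{e:dyadic1} and \eqref{e:dyadic2}, the norm of $\Op(V_j)$ for $\|\cdot\|_\eta$ is $\lesssim(1+j)e^{-\eta j/2}$. This is summable, so the partial sums of $\sum\Op(V_j)$ give the required smoothing operators. Smoothing operators are bounded for $\|\cdot\|_\eta$ by Lemma \ref{l:norm}.
\end{proof}

\section{Action of the automorphism on smooth forms}\label{s:action}

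\subsection{Decay in the flat norm}
Recall that
\[
L=d_p^{-1}f^*\qquad\text{and}\qquad\lambda=(\delta/d_p)^{1/2}<1.
\]
We use the following results of \cite{DS10JAG}, see also \cite[Proposition 2.6 and \S3.1]{BD}. The Green currents $T_+$ and $T_-$ are positive and closed, of bi-degrees $(p,p)$ and $(k-p,k-p)$, and satisfy $f^*T_+=d_pT_+$ and $f_*T_-=d_pT_-$. The current $T_-$ is a positive multiple of $\lim d_p^{-n}(f^n)_*\omega^{k-p}$. If $\alpha$ is the harmonic form in $\{T_+\}$, then $L^n\alpha\wedge T_-\to T_+\wedge T_-=\mu$.

For a $(p,p)$-form $v$, set
\[
\ell(v):=\langle T_-,v\rangle\qquad\text{and}\qquad Jv:=v-\ell(v)\alpha.
\]
The functional $\ell$ vanishes on $\de$-exact and $\db$-exact forms. We have $\ell\circ L=\ell$ and $\ell(\alpha)=1$, so $J$ is a projection onto $\ker\ell$. For every smooth function $\varphi$,
\begin{equation}\label{e:mu}
\langle\mu,\varphi\rangle=\lim_{n\to\infty}\ell(\varphi L^n\alpha).
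\end{equation}

\begin{lemma}\label{l:growth}
Let $a>1$. For every sufficiently small $\eta>0$, every $(q,r)$-form $v$ and every $n\ge0$, we have
\[
\|L^nv\|_\eta\lesssim(a\lambda^{\nu})^n\|v\|_\eta,
\]
where $\nu\in\{0,1,2\}$ is the number of entries of $(q,r)$ that differ from $p$. In bi-degree $(p,p)$ we also have $|\ell(v)|\lesssim\|v\|_\eta$.
\end{lemma}

\begin{proof}
If $v\prec(T,T')$, then $L^nv\prec(L^nT,L^nT')$. Computing masses in cohomology, we get
\[
\|L^nv\|_*\lesssim\|L^n\|_{H^{q,q}}^{1/2}\|L^n\|_{H^{r,r}}^{1/2}\|v\|_*\lesssim(a^{1/2}\lambda^\nu)^n\|v\|_*.
\]
Let $\Lambda\ge1$ bound the norm of $L$ for $\|\cdot\|_\infty$. The first assertion follows by interpolation as soon as $(\Lambda\lambda^{-2})^\eta\le a^{1/2}$. The powers of $L$ are bounded on $H^{p,p}$, so $|\int L^nv\wedge\omega^{k-p}|\lesssim\|L^nv\|_*\lesssim\|v\|_*$ in bi-degree $(p,p)$. Letting $n\to\infty$ gives the second assertion.
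\end{proof}

In the rest of this section we fix $a>1$ and any $\eta$ as in Lemma \ref{l:growth}. Constants may depend on $a$, $\eta$ and the parameter $s$ below. They never depend on the forms, and they depend on $n$ only when they are written $C_n$.

\begin{definition}
The \emph{normal norm} of a form or function $v$ is
\[
\Nn(v):=\|v\|_\eta+\|\de v\|_\eta+\|\db v\|_\eta+\|\de\db v\|_\eta.
\]
The \emph{flat norm} $\Fn(v)$ of a $(p,p)$-form $v$ is the infimum of $\sum_{j=0}^3\|A_j\|_\eta$ over the decompositions
\begin{equation}\label{e:flat}
v=A_0+\de A_1+\db A_2+\de\db A_3,
\end{equation}
where $A_0,\dots,A_3$ have bi-degrees $(p,p)$, $(p-1,p)$, $(p,p-1)$ and $(p-1,p-1)$.
\end{definition}

\begin{lemma}\label{l:NF}
Let $v$ be a $(p,p)$-form and $g$ a smooth function.
\begin{enumerate}
\item[(i)] $\Fn$ is a norm and $|\ell(v)|\lesssim\Fn(v)\le\Nn(v)$. If $S$ is a fixed smoothing operator, then $\Nn(Sv)\lesssim\Fn(v)$.
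\item[(ii)] For both $\Nn$ and $\Fn$, the operator $J$ is bounded and $L^n$ has norm $\lesssim a^n$.
\item[(iii)] $\Nn(gv)\lesssim\Nn(g)\Nn(v)$, $\ \Fn(gv)\lesssim\Nn(g)\Fn(v)$, and $\Nn(g)\lesssim\|g\|_{\Cc^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stokes' formula and Lemma \ref{l:norm} give $|\int v\wedge\Phi|\lesssim\Fn(v)\|\Phi\|_{\Cc^2}$ for every test form $\Phi$. We also have $\ell(v)=\ell(A_0)$ in \eqref{e:flat}. This proves (i). Assertion (ii) follows from (i) and Lemma \ref{l:growth}, since $L$ commutes with $\de$ and $\db$. For (iii), use Lemma \ref{l:norm} and the Leibniz rule. In the case of $\Fn$, the identities needed are $g\de A_1=\de(gA_1)-\de g\wedge A_1$, its analogue for $\db$, and
\[
g\,\de\db A_3=\de\db(gA_3)-\de(\db g\wedge A_3)+\db(\de g\wedge A_3)+\de\db g\wedge A_3.\qedhere
\]
\end{proof}

The next identity computes a product of morphisms of an acyclic complex, in a given degree, from their action in the two adjacent degrees.

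\begin{lemma}\label{l:algebra}
Let $\mathfrak d,\mathfrak h$ be endomorphisms of a vector space with $\mathfrak d^2=0$ and $\mathfrak d\mathfrak h+\mathfrak h\mathfrak d=\id$. Let $W=R_n\cdots R_1$, where every $R_j$ commutes with $\mathfrak d$. Let $W_j$ be the product obtained from $W$ by replacing $R_j$ with $\mathfrak h(R_j\mathfrak h-\mathfrak hR_j)$. Then
\[
W=\mathfrak hW\mathfrak d+\mathfrak dW\mathfrak h+\sum_{j=1}^n\mathfrak dW_j\mathfrak d.
\]
\end{lemma}

\begin{proof}
Set $Z_j:=R_j\mathfrak h-\mathfrak hR_j$. We have
\[
W=\mathfrak hW\mathfrak d+\mathfrak d\mathfrak hW\qquad\text{and}\qquad
\mathfrak hW=W\mathfrak h-\sum_jR_n\cdots R_{j+1}Z_jR_{j-1}\cdots R_1.
\]
Since $\mathfrak dZ_j+Z_j\mathfrak d=R_j-R_j=0$ and $\mathfrak d=\mathfrak d\mathfrak h\mathfrak d$, we get $\mathfrak dZ_j=\mathfrak d\mathfrak h\mathfrak dZ_j=-\mathfrak d\mathfrak hZ_j\mathfrak d$. Apply $\mathfrak d$ to the second displayed identity and substitute in the first.
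\end{proof}

\begin{proposition}\label{p:decay}
For every $(p,p)$-form $v$ and every $n\ge0$, we have
\[
\Fn(L^nJv)\lesssim(a^2\lambda^2)^n\,\Nn(v).
\]
\end{proposition}

\begin{proof}
We can assume that $\ell(v)=0$, $\Nn(v)\le1$ and $n\ge1$. Set $b:=a\lambda^2$. It is enough to prove that $\Fn(L^nv)\lesssim n^5b^n$. We call the four bi-degrees $(p\pm1,p\pm1)$ the \emph{corners}. By Lemma \ref{l:growth}, $L^n$ has norm $\lesssim b^n$ in each corner.

\medskip\noindent{\bf Step 1: the harmonic part.}
Set $h_n:=HL^nv$ and $e_n:=GL^n\de\db v$. We have $\|e_n\|_\eta\lesssim b^n$. By \eqref{e:hodge}, $L^nv-h_n-e_n$ is a sum of $\de$-exact and $\db$-exact forms. Applying $HL$ and $\ell$ gives
\[
h_{n+1}=HLh_n+O(b^n)\qquad\text{and}\qquad\ell(h_n)=O(b^n).
\]
On the finite-dimensional space of harmonic $(p,p)$-forms, $HL$ is the action of $L$ on cohomology. It commutes with $J$, and its spectral radius on $\ker\ell$ is at most $\lambda^2<b$ because the action is simple. From $Jh_{n+1}=HLJh_n+O(b^n)$ we get $Jh_n=O(b^n)$, and hence $h_n=O(b^n)$.

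\medskip\noindent{\bf Step 2: reduction to $\ker H$.}
The operator $D:=PLP$ commutes with $\de$ and $\db$, and agrees with $L$ on $\de\db$-exact forms. We have $PL=DP+PLH$. The forms in the image of $LH$ are $\de$-closed and $\db$-closed, so $PLH=\de\db GLH$ by \eqref{e:hodge}. By induction, in every bi-degree,
\begin{equation}\label{e:duhamel}
PL^n=D^n+\sum_{j=0}^{n-1}L^{n-1-j}(PLH)L^j.
\end{equation}
In particular, $D^n$ has norm $\lesssim nb^n$ for $\|\cdot\|_\eta$ in each corner.

When \eqref{e:duhamel} is applied to $v$, the term of index $j$ equals $\de\db L^{n-1-j}GLh_j$. Its flat norm is $\lesssim b^n$ by Step 1, because $GLh_j$ lies in the corner $(p-1,p-1)$. It remains to show that $\Fn(D^nw)\lesssim n^5b^n$ for $w:=Pv$. Note that $\Nn(w)\lesssim1$.

\medskip\noindent{\bf Step 3: moving to the corners.}
The space $\ker H$ is preserved by $D,K,K',\de,\db$. By \eqref{e:homotopy}, Lemma \ref{l:algebra} applies on this space with $(\mathfrak d,\mathfrak h)=(\db,K)$. Setting $Z:=K(DK-KD)$, we obtain
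\begin{equation}\label{e:first}
D^nw=KD^n\db w+\db D^nKw+\sum_{j=1}^n\db D^{n-j}ZD^{j-1}\db w.
\end{equation}
The operator $Z$ is bounded, has bi-degree $(0,-2)$, and commutes with $\de$ by \eqref{e:homotopy}. Each term of \eqref{e:first} has the form $KW\xi$ or $\db W\xi$. Here $W$ is a product of $n$ factors, all equal to $D$ except for at most one $Z$. The form $\xi\in\{\db w,Kw\}$ has bi-degree $(p,p\pm1)$, and $\|\xi\|_\eta+\|\de\xi\|_\eta\lesssim1$ since $\de Kw=-K\de w$.

Apply Lemma \ref{l:algebra} to $W$, this time with $(\mathfrak d,\mathfrak h)=(\de,K')$. We get
\[
W\xi=\xi'+\de\xi'',\qquad\text{where}\quad\xi':=K'W\de\xi,\quad\xi'':=WK'\xi+\sum_{j=1}^nW_j\de\xi.
\]
The forms $\de\xi$ and $K'\xi$ lie in corners. Each of the products $W,W_j$ has at most two factors other than $D$. These belong to a fixed finite set of bounded operators, and each of them lowers one or both indices from $p+1$ to $p-1$. The remaining factors thus form at most three powers of $D$, each acting in a corner, with total exponent at least $n-2$. By Step 2, each of $W\de\xi$, $WK'\xi$ and $W_j\de\xi$ has norm $\lesssim n^3b^n$. Hence $\|\xi'\|_\eta+\|\xi''\|_\eta\lesssim n^4b^n$.

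Finally, $KW\xi=K\xi'-\de K\xi''$ and $\db W\xi=\db\xi'-\de\db\xi''$. So each of the $n+2$ terms in \eqref{e:first} has flat norm $\lesssim n^4b^n$, and the proposition follows.
\end{proof}

\subsection{Contraction of the intermediate norms}
For $0<s<1$, consider the norm
\[
\|\cdot\|_{(s)}:=[\Nn,\Fn]_s
\]
on $(p,p)$-forms. It lies between $\Fn$ and $\Nn$. We first prove an inequality of Lasota--Yorke type.

\begin{lemma}\label{l:LY}
Set $\rho_s:=a\lambda^{2\min(s,1-s)}$. There are constants $C$ and $C_n$ such that, for every $(p,p)$-form $v$ and every $n\geq 0$,
\[
\|L^nv\|_{(s)}\le C\rho_s^n\|v\|_{(s)}+C_n\Fn(v).
\]
\end{lemma}

\begin{proof}
Assume that $v\neq0$ and set $x:=\Nn(v)$, $y:=\Fn(v)$. We first show that
\begin{equation}\label{e:atom}
\|L^nv\|_{(s)}\lesssim\rho_s^n\,x^{1-s}y^s+C_ny.
\end{equation}
By \eqref{e:hodge}, $v=Hv+v_1+v_2+v_3+v_4$, where
\[
v_1:=\de\db Gv,\qquad v_2:=-\de G\db v,\qquad v_3:=\db G\de v,\qquad v_4:=G\de\db v.
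\]
The term $Hv$ contributes at most $C_ny$, by Lemma \ref{l:NF}.

\medskip\noindent{\bf Normal norms.}
We have
\[
v_2=K\db v-v_4,\qquad v_3=K'\de v-v_4,\qquad\de v_4=-K\de\db v,\qquad\db v_4=K'\de\db v.
\]
So the five forms $v_2,v_3,v_4,\de v_4,\db v_4$ have $\|\cdot\|_\eta$-norm $\lesssim x$. By Proposition \ref{p:green} with $\tau=\lambda^{2n}$ and Lemma \ref{l:NF}(i), their norms are also $\lesssim\lambda^{2n}x+C_ny$. By subtraction, $\|v_1\|_\eta\lesssim x$. The only other derivatives of the $v_j$ that may be non-zero are
\[
\db v_2=\db v-\db v_4,\qquad\de v_3=\de v-\de v_4,\qquad\de\db v_4=\de\db v,
\]
and they have norm $\lesssim x$. Lemma \ref{l:growth} now gives, for $j=2,3$,
\begin{equation}\label{e:N}
\Nn(L^nv_1)\lesssim a^nx,\qquad\Nn(L^nv_j)\lesssim(a\lambda)^nx+C_ny,\qquad\Nn(L^nv_4)\lesssim(a\lambda^2)^nx+C_ny.
\end{equation}

\medskip\noindent{\bf Flat norms.}
Choose a decomposition \eqref{e:flat} with $\sum\|A_j\|_\eta\le2y$. Using \eqref{e:hodge} and \eqref{e:homotopy}, we compute
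\begin{align*}
v_1&=\de\db(GA_0+KA_1-K'A_2+A_3),\\
v_1+v_2=\de K'v&=\de(K'A_0+A_1)+\de\db(A_3-K'A_2),\\
v_1+v_3=\db Kv&=\db(KA_0+A_2)+\de\db(A_3+KA_1).
\end{align*}
All the forms in parentheses have norm $\lesssim y$. By subtraction, $\Fn(v_4)\lesssim y$. Lemma \ref{l:growth} gives, for $j=2,3$,
\begin{equation}\label{e:F}
\Fn(L^nv_1)\lesssim(a\lambda^2)^ny,\qquad\Fn(L^nv_j)\lesssim(a\lambda)^ny,\qquad\Fn(L^nv_4)\lesssim a^ny.
\end{equation}
Insert \eqref{e:N} and \eqref{e:F} in the inequality $\|\cdot\|_{(s)}\le\Nn^{1-s}\Fn^s$. The three resulting rates are $a\lambda^{2s}$, $a\lambda$ and $a\lambda^{2-2s}$. They are at most $\rho_s$, which proves \eqref{e:atom}.

\medskip\noindent{\bf Conclusion.}
It is enough to find a finite decomposition $v=\sum w_j$ with
\[
\sum\Nn(w_j)^{1-s}\Fn(w_j)^s\le5\|v\|_{(s)}\qquad\text{and}\qquad\sum\Fn(w_j)\le5y,
\]
since we can then apply \eqref{e:atom} to each term. Start with a decomposition for which the first sum is at most $2\|v\|_{(s)}$, and define $\epsilon>0$ by $\epsilon^{1-s}\|v\|_{(s)}=y$. Keep the terms with $\Fn(w_j)\le\epsilon\Nn(w_j)$. The sum of their flat norms is at most $2\epsilon^{1-s}\|v\|_{(s)}=2y$. Replace all the other terms by their sum $w$. Then $\Nn(w)\le2\epsilon^{-s}\|v\|_{(s)}$ and $\Fn(w)\le3y=3\epsilon^{1-s}\|v\|_{(s)}$. Hence $\Nn(w)^{1-s}\Fn(w)^s\le3\|v\|_{(s)}$, and the new decomposition is as required.
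\end{proof}

\begin{proposition}\label{p:gap}
Let $0<s\le1/2$ and $s'\in\{s,1-s\}$. For every $(p,p)$-form $v$ and every $n\ge0$,
\[
\|L^nJv\|_{(s')}\lesssim(a^3\lambda^{2s})^n\|v\|_{(s')}\qquad\text{and}\qquad
\|L^nJv\|_{(1-s)}\lesssim(a^2\lambda^{2-4s})^n\|v\|_{(s)}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:NF}(ii) and Proposition \ref{p:decay}, the form $w_n:=L^nJv$ satisfies
\begin{equation}\label{e:three}
\Nn(w_n)\lesssim a^n\Nn(v),\qquad\Fn(w_n)\lesssim a^n\Fn(v),\qquad\Fn(w_n)\lesssim(a^2\lambda^2)^n\Nn(v).
\end{equation}
Raise these inequalities to the powers $s$, $s$, $1-2s$ and multiply them. We obtain
\[
\|w_n\|_{(1-s)}\le\Nn(w_n)^s\Fn(w_n)^{1-s}\lesssim(a^2\lambda^{2-4s})^n\,\Nn(v)^{1-s}\Fn(v)^s.
\]
The left-hand side is a seminorm in $v$, so the second estimate follows.

Set $\rho:=a^3\lambda^{2s}$. In the same way, the last two inequalities in \eqref{e:three}, raised to the powers $s'$ and $1-s'\ge s$, give $\Fn(w_m)\lesssim\rho^m\|v\|_{(s')}$. Since $\rho_{s'}<\rho$, we can fix $n$ with $C\rho_{s'}^n\le\rho^n/2$ in Lemma \ref{l:LY}. Applying that lemma to $w_m$, we see that $x_m:=\rho^{-m}\|w_m\|_{(s')}$ satisfies
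\[
x_{m+n}\le\tfrac12x_m+C'\|v\|_{(s')}
\]
with $C'$ independent of $m$ and $v$. As $x_m\lesssim\|v\|_{(s')}$ for $m<n$, this bound holds for all $m$.
\end{proof}

\section{Rate of mixing, spectral gap, and limit theorems}

Take $0<s\le1/2$ and $a>1$ with $a^3\lambda^{2s}<1$, and let $\eta$ be as in Lemma \ref{l:growth}. These parameters will be specified in each proof. For a function $\varphi$ and $n\ge0$, set
\[
U_n\varphi:=\varphi\circ f^n\qquad\text{and}\qquad Q_n\varphi:=\varphi\circ f^n-\langle\mu,\varphi\rangle.
\]
In expressions such as $g_0Q_mg_1U_ng_2$, each operator acts on everything to its right. We begin by transferring Proposition \ref{p:gap} from forms to functions.

\begin{lemma}\label{l:functions}
For $s'\in\{s,1-s\}$, the limit $|\varphi|_{s'}:=\lim_{m\to\infty}\|\varphi L^m\alpha\|_{(s')}$ exists and defines a seminorm on smooth functions. For smooth $g,\varphi$ and $n\ge0$, we have
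\begin{enumerate}
\item[(i)] $|\langle\mu,\varphi\rangle|\lesssim|\varphi|_{s'}$ and $|g\varphi|_{s'}\lesssim\Nn(g)|\varphi|_{s'}$;
\item[(ii)] $|Q_n\varphi|_{s'}\lesssim(a^3\lambda^{2s})^n|\varphi|_{s'}$ and $|U_n\varphi|_{s'}\lesssim|\varphi|_{s'}$;
\item[(iii)] $|Q_n\varphi|_{1-s}\lesssim(a^2\lambda^{2-4s})^n|\varphi|_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{l:NF}(iii) and interpolation give $\|gv\|_{(s')}\lesssim\Nn(g)\|v\|_{(s')}$. Since $L^{m+1}\alpha-L^m\alpha=L^mJL\alpha$, the sequence $L^m\alpha$ is Cauchy for $\|\cdot\|_{(s')}$ by Proposition \ref{p:gap}. So is $\varphi L^m\alpha$, and the limit exists. Assertion (i) follows, using \eqref{e:mu} and $|\ell|\lesssim\Fn\le\|\cdot\|_{(s')}$.

By (i), it is enough to prove (ii) and (iii) when $\langle\mu,\varphi\rangle=0$. We have
\[
(\varphi\circ f^n)L^{m+n}\alpha=L^nJ(\varphi L^m\alpha)+\ell(\varphi L^m\alpha)L^n\alpha.
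\]
The last term tends to $0$ as $m\to\infty$, by \eqref{e:mu}. We conclude with Proposition \ref{p:gap}.
\end{proof}

The next lemma allows us to pass to less regular observables. Given $r\ge1$ and $0<t<1$, let $\|g\|_{r,t}$ be the infimum of
\[
\sum_m\|\psi_m\|_{L^r(\mu)}^{1-t}\Nn(\psi_m)^t
\]
over the series $\sum\psi_m$ of smooth functions that converge to $g$ in $L^r(\mu)$.

\begin{lemma}\label{l:approx}
\begin{enumerate}
\item[(i)] If $0<t<\gamma/2\le1$, then $\|g\|_{r,t}\lesssim\|g\|_{\Cc^\gamma}$, uniformly in $r$.
\item[(ii)] Given $r\ge1$ and $0<t<1$, we have $\|g\|_{r,t}\lesssim\|g\|_{\DSH}$ if $\eta$ is small enough.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we construct smooth approximations $g_m$, $m\ge1$, and use the series $g_1+\sum(g_{m+1}-g_m)$. Fix a finite atlas and smooth cut-off functions $\chi_j$, compactly supported in the charts, with $\sum\chi_j^2=1$. For a function $\varphi$, let $\mathcal R_m\varphi:=\sum\chi_j^2\varphi_{j,m}$, where $\varphi_{j,m}$ is the convolution of $\varphi$ in the $j$-th chart with a radial mollifier at scale $\epsilon_0e^{-m}$. Here $\epsilon_0>0$ is small and fixed.

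\medskip
(i) Assume that $\|g\|_{\Cc^\gamma}\le1$ and take $g_m:=\mathcal R_mg$. Then $\|g-g_m\|_\infty\lesssim e^{-\gamma m}$ and $\Nn(g_m)\lesssim\|g_m\|_{\Cc^2}\lesssim e^{(2-\gamma)m}$. Hence $\|g\|_{r,t}\lesssim\sum e^{(2t-\gamma)m}<\infty$.

\medskip
(ii) By linearity, we can assume that $i\de\db g\ge-\omega$ and $\max g=0$. Such functions satisfy uniform bounds $\|\nabla g\|_{L^1}\lesssim1$ and, by Skoda's theorem, $\int e^{-cg}\omega^k\lesssim1$. Here and below, $c$ denotes various positive constants. Take $g_m:=\mathcal R_m\max(g,-m)$. Then
\[
\|g-g_m\|_{L^1(\omega^k)}\lesssim e^{-cm}\qquad\text{and}\qquad\|g_m\|_{\Cc^2}\lesssim me^{2m}.
\]

Each local convolution takes values in $[-m,0]$ and becomes plurisubharmonic after adding a fixed multiple of $|z|^2$. So $g_m$ is a combination, with coefficients $O(m)$, of a bounded number of functions $\chi^2w$, where $\chi$ is one of the $\chi_j$ and $w$ is smooth and plurisubharmonic near the support of $\chi$, with $1\le w\le2$. By the Cauchy--Schwarz inequality, for a large constant $C$ independent of $w$,
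\[
\Omega:=C\omega+i\de\db(\chi^2w^2)\ \ge\ \omega+\chi^2(i\de\db w+i\de w\wedge\db w).
\]
Thus $\Omega$ is a K\"ahler form in a fixed class, and $\chi^2w$ and its images under $\de$, $\db$, $\de\db$ have bounded pointwise $\Omega$-norms. By Lemma \ref{l:dom}(iii), their norms $\|\cdot\|_*$ are bounded. It follows that
\[
\|g_m\|_{\DSH}\lesssim m\qquad\text{and}\qquad\Nn(g_m)\lesssim m^{1-\eta}(me^{2m})^\eta=me^{2\eta m}.
\]

The measure $\mu$ has a H\"older continuous super-potential \cite[Proposition 3.4.2 and Theorem 4.2.1]{DS10JAG}. By \cite{DN}, this implies that
\[
\|\varphi\|_{L^1(\mu)}\lesssim\|\varphi\|_{L^1(\omega^k)}^c\quad\text{and}\quad\langle\mu,e^{c|\varphi|}\rangle\lesssim1\qquad\text{whenever }\|\varphi\|_{\DSH}\le1.
\]
Hence $\|g-g_m\|_{L^1(\mu)}\lesssim me^{-cm}$ and $\|g-g_m\|_{L^{2r}(\mu)}\lesssim m$. H\"older's inequality gives $\|g-g_m\|_{L^r(\mu)}\lesssim e^{-c_rm}$, with $c_r>0$ independent of $\eta$. The assertion follows when $2\eta t<c_r(1-t)$.
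\end{proof}

We use the lemma as follows. Let $M$ be a $(\kappa+1)$-linear form on $L^r(\mu)$, where $r=\kappa+1$. Assume that $|M|\le2^\kappa\prod\|g_j\|_{L^r(\mu)}$, and that $|M|\le C^{\kappa+1}\epsilon\prod\Nn(g_j)$ for smooth arguments, with $C\ge1$ and $\epsilon>0$. Expand each argument in a series of smooth functions, and bound each term by the geometric mean of these two estimates with weights $1-t$ and $t$. We obtain
\begin{equation}\label{e:interp}
|M(g_0,\dots,g_\kappa)|\le(2C)^{\kappa+1}\epsilon^t\prod_{j=0}^\kappa\|g_j\|_{r,t}.
\end{equation}

\begin{proof}[End of the proof of Theorem \ref{t:mixing}]
Set $m_j:=n_j-n_{j-1}$. By the invariance of $\mu$, the difference in \eqref{e:main} equals
\[
M(g_0,\dots,g_\kappa):=\langle\mu,\ g_0U_{m_1}g_1\cdots g_{l-1}Q_{m_l}g_l\cdots U_{m_\kappa}g_\kappa\rangle,
\]
where $Q$ occurs at the $l$-th place and $U$ at all the others. H\"older's inequality gives $|M|\le2\prod\|g_j\|_{L^{\kappa+1}(\mu)}$. For smooth $g_j$, apply Lemma \ref{l:functions} from right to left, starting with $|g_\kappa|_s\lesssim\Nn(g_\kappa)|1|_s$. Use the seminorm $|\cdot|_s$ up to the operator $Q_{m_l}$, then assertion (iii), and then the seminorm $|\cdot|_{1-s}$. This gives
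\[
|M|\le C^{\kappa+1}(a^2\lambda^{2-4s})^{m_l}\prod\Nn(g_j),
\]
with $C$ independent of $\kappa$, $l$ and the $m_j$.

Since $\lambda^2<\delta'/d_p$, we can choose $t<\gamma/2$ close to $\gamma/2$, then $s$ close to $0$, and then $a$ close to $1$, so that
\[
a^3\lambda^{2s}<1\qquad\text{and}\qquad(a^2\lambda^{2-4s})^t\le(\delta'/d_p)^{\gamma/2}.
\]
Now \eqref{e:main} follows from \eqref{e:interp} and Lemma \ref{l:approx}(i). For d.s.h.\ observables, make the same choices with $\gamma=2$, and take $\eta$ so small that Lemma \ref{l:approx}(ii) also holds for $r=\kappa+1$. Finally, the estimate of Definition \ref{d:mixing} is obtained by applying \eqref{e:main} $\kappa$ times, splitting off one observable each time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gap}]
Set $\theta:=(\delta'/d_p)^{\gamma/4}$. Take $s=1/2$, and choose $t<\gamma/2$ and $a>1$ with $(a^3\lambda)^t\le\theta$. For integers $m_1,\dots,m_\kappa\ge0$, set
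\[
M_{m_1,\dots,m_\kappa}(g_0,\dots,g_\kappa):=\langle\mu,\ g_0Q_{m_1}g_1Q_{m_2}\cdots g_{\kappa-1}Q_{m_\kappa}g_\kappa\rangle.
\]
Expanding the $Q_{m_j}$ shows that this is bounded by $2^\kappa\prod\|g_j\|_{L^{\kappa+1}(\mu)}$. For smooth arguments, Lemma \ref{l:functions}(i) and (ii) bound it by $C^{\kappa+1}(a^3\lambda)^{m_1+\dots+m_\kappa}\prod\Nn(g_j)$. By \eqref{e:interp} and Lemma \ref{l:approx}(i), there is $C_0\ge1$, independent of $\kappa$ and the $m_j$, such that
\begin{equation}\label{e:multigap}
|M_{m_1,\dots,m_\kappa}(g_0,\dots,g_\kappa)|\le C_0^{\kappa+1}\theta^{m_1+\dots+m_\kappa}\prod_{j=0}^\kappa\|g_j\|_{\Cc^\gamma}.
\end{equation}
Define
\[
\|\varphi\|_\diamond:=|\langle\mu,\varphi\rangle|+\sup\frac{|M_{m_1,\dots,m_\kappa}(g_0,\dots,g_{\kappa-1},\varphi)|}{C_0^\kappa\,\theta^{m_1+\dots+m_\kappa}},
\]
where the supremum is over all $\kappa\ge1$, all $m_j\ge0$ and all $g_j$ with $\|g_j\|_{\Cc^\gamma}\le1$.

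Assertion (i) follows from \eqref{e:multigap}. Assertion (iii) follows from $\langle\mu,Q_1\varphi\rangle=0$ and $Q_mQ_1=Q_{m+1}$. For (ii), assume that $\|g\|_{\Cc^\gamma}\le1$. We have $\langle\mu,gQ_0\varphi\rangle=M_0(g,\varphi)$ and
\[
M_{m_1,\dots,m_\kappa}(g_0,\dots,g_{\kappa-1},gQ_0\varphi)=M_{m_1,\dots,m_\kappa,0}(g_0,\dots,g_{\kappa-1},g,\varphi).
\]
Hence $\|gQ_0\varphi\|_\diamond\le2C_0\|\varphi\|_\diamond$. Since $g\varphi=gQ_0\varphi+\langle\mu,\varphi\rangle g$, we conclude with (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:limit}]
We follow the spectral method of Nagaev and Guivarc'h, see \cite{HH}. Choose $\gamma$ with $g\in\Cc^\gamma$, and let $\mathcal B$ be the completion of the quotient of $\Cc^\gamma(X)$ by the kernel of $\|\cdot\|_\diamond$. By Theorem \ref{t:gap}, $\mu$ is a bounded functional on $\mathcal B$, and $\mathcal L_z\varphi:=e^{zg}\,\varphi\circ f$ is a holomorphic family of bounded operators on $\mathcal B$. We have
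\begin{equation}\label{e:coding}
\Big\langle\mu,\exp\sum_{j=0}^{n-1}z_j\,g\circ f^j\Big\rangle=\langle\mu,\mathcal L_{z_0}\cdots\mathcal L_{z_{n-1}}1\rangle.
\end{equation}
Moreover, $\mathcal L_0=\Pi+Q_1$, where $\Pi\varphi:=\langle\mu,\varphi\rangle1$ is a projection of rank one, $\Pi Q_1=Q_1\Pi=0$, and $\|Q_1\|<1$.

By perturbation of a simple isolated eigenvalue, there are holomorphic functions $\mathcal P$ and $c$ near $0$, with $\mathcal P(0)=0$ and $c(0)=1$, and a number $\theta_0<1$, such that
\[
\langle\mu,e^{zS_n}\rangle=e^{n\mathcal P(z)}c_n(z),\qquad c_n(z)=c(z)+O(\theta_0^n),
\]
uniformly on a small disc. So $n^{-1}\log\langle\mu,e^{zS_n}\rangle\to\mathcal P(z)$ uniformly near $0$. Differentiating gives $\mathcal P'(0)=0$ and $\mathcal P''(0)=\lim n^{-1}\langle\mu,S_n^2\rangle=\sigma^2$. Assume from now on that $\sigma>0$.

\medskip
(i) The $c_n$ are holomorphic and uniformly bounded, with $c_n(0)=1$. Hence $c_n(z)=1+O(z)$ uniformly in $n$. For a small $\epsilon_1>0$ and real $t$ with $|t|\le\epsilon_1\sqrt n$, we deduce that
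\[
\big|\langle\mu,e^{itS_n/(\sigma\sqrt n)}\rangle-e^{-t^2/2}\big|\lesssim n^{-1/2}(|t|+|t|^3)e^{-t^2/4}.
\]
Esseen's smoothing inequality \cite[XVI.3]{Feller} gives the assertion.

\medskip
(ii) The theorem of Plachky--Steinebach \cite{PS} states the following. If $n^{-1}\log\langle\mu,e^{tS_n}\rangle$ converges on an interval $(0,t_0)$ to a differentiable strictly convex function $\mathcal P$, then $n^{-1}\log\mu\{S_n>n\epsilon\}\to\mathcal P(t)-t\epsilon$ for $\epsilon=\mathcal P'(t)$ and $0<t<t_0$. It applies here because $\mathcal P''(0)>0$.

\medskip
(iii) Gou\"ezel \cite[Theorem 2.1 and Proposition 2.3]{Gouezel} proves the invariance principle, with any error exponent $\beta>1/4$, for a bounded process under the following hypothesis. For small real $t_j$, its joint characteristic functions have the form $\langle\xi_0,\mathcal M_{t_{n-1}}\cdots\mathcal M_{t_0}u_0\rangle$, where the $\mathcal M_t$ are operators on a Banach space, $t\mapsto\mathcal M_t$ is norm continuous at $0$, and $\mathcal M_0$ has a simple eigenvalue $1$ with the rest of its spectrum in a disc of radius less than $1$. By \eqref{e:coding}, this holds for the adjoints $\mathcal M_t:=\mathcal L_{it}^*$, with $u_0=\mu$ and $\xi_0$ the evaluation at the function $1$.
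\end{proof}

\begin{remark}\label{r:sharp}
The rate in Theorem \ref{t:mixing} cannot be improved in general. Let $f$ be the automorphism of $X=(\C/\Z[i])^2$ given by $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and set $\varrho:=(3+\sqrt5)/2$. The eigenvalues of $f^*$ on $H^{1,1}$ are $\varrho^2,1,1,\varrho^{-2}$. So $d_1=\varrho^2$ and $\delta=1$, and $\mu$ is the Haar measure. For $\xi\in\Z^2\setminus\{0\}$, the function $c_\xi(z):=\cos(2\pi\,\xi\cdot\operatorname{Re}z)$ has mean zero and satisfies $c_\xi\circ f=c_{A\xi}$. For a fixed $\xi$, we thus have
\[
\langle\mu,\ c_{A^n\xi}\cdot(c_{A^{-n}\xi}\circ f^{2n})\rangle=\tfrac12\qquad\text{and}\qquad\|c_{A^{\pm n}\xi}\|_{\Cc^\gamma}\lesssim\varrho^{\gamma n}.
\]
In Definition \ref{d:mixing}, take these two functions as $g_0$ and $g_1$, take $g_j=1$ for $j\ge2$, and set $n_j=2nj$. We get $\theta_\kappa^{2n}\varrho^{2\gamma n}\gtrsim1$ for all $n$, that is,
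\[
\theta_\kappa\ge\varrho^{-\gamma}=(\delta/d_1)^{\gamma/2}.
\]
Since $\|\cdot\|_{\DSH}\lesssim\|\cdot\|_{\Cc^2}$, the same example gives $\theta_\kappa\ge\delta/d_1$ for d.s.h.\ observables. We do not claim that the exponent $\gamma/4$ in Theorem \ref{t:gap} is optimal.
\end{remark}

\end{document}
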